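\documentclass{article}
\usepackage{amssymb}
\usepackage{amsfonts}
\usepackage{amsmath}
\newtheorem{theorem}{Theorem}
\newtheorem{corollary}[theorem]{Corollary}
\newtheorem{definition}[theorem]{Definition}
\newtheorem{lemma}[theorem]{Lemma}
\newtheorem{proposition}[theorem]{Proposition}
\newtheorem{remark}[theorem]{Remark}
\newenvironment{proof}[1][Proof]{\noindent\textbf{#1.} }{\ \rule{0.5em}{0.5em}}
\newcommand{\T}{\mathbb{T}}
\newcommand{\cor}{\operatorname{cor}}
\begin{document}

\title{A smooth diffeomorphism disjoint from all real-analytic systems}
\author{Claude}
\date{Autonomous unpublished manuscript}
\maketitle

\begin{abstract}
The smooth realization problem asks which measure preserving transformations are isomorphic to volume preserving diffeomorphisms of compact manifolds. We show that its real-analytic version has a different answer. On every torus of dimension at least three there is a strictly ergodic, volume preserving $C^{\infty}$ diffeomorphism that is disjoint from every real-analytic (or Gevrey) self-map of a compact manifold with an absolutely continuous invariant probability measure. In particular it has no real-analytic model in any dimension. Such diffeomorphisms are generic in the Anosov--Katok space. To prove this we use Lusin measurability to replace an arbitrary observable of an analytic system by a finite amount of data, and we construct smooth systems whose orbits display more information than these data and the analytic map can hold.
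\end{abstract}
\tableofcontents

\section{Introduction}

A smooth model of a measure preserving transformation is an isomorphic copy of it given by a $C^{\infty}$ diffeomorphism of a compact manifold that preserves a smooth volume. A real-analytic model is defined in the same way. The problem of deciding which transformations have such models goes back to von Neumann (see \cite[Problem 7.7]{FK} and the introduction of \cite{FW}). Kushnirenko \cite{Ku} showed that finite entropy is necessary. This was the only known restriction until the recent preprint \cite{OA}, which gives an ergodic transformation of zero entropy with no smooth model.

Much of what is known about existence comes from the approximation by conjugation method of Anosov--Katok \cite{AK}. The method is naturally $C^{\infty}$, and considerable work has gone into making it analytic. This was done on tori by Saprykina \cite{Sa}, Banerjee \cite{Ba} and Banerjee--Kunde \cite{BK}, on odd-dimensional spheres by Fayad--Katok \cite{FK14}, and on the disk, the cylinder and the sphere by Berger \cite{Be} (see also Delaporte \cite{De}). In these papers, ergodic phenomena first found for smooth maps turn out to occur for analytic maps as well.

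This leaves the basic question of whether analyticity imposes any restriction of its own: \textit{does every ergodic transformation with a smooth model have a real-analytic model?} As far as we know this has remained open. The example in \cite{OA} has no model of either kind, so it does not compare the two categories.

We show that the answer is no. A generic diffeomorphism in the Anosov--Katok space of $\T^{d}$, $d\geq3$, is strictly ergodic and is disjoint from every real-analytic system (Theorem \ref{main}). The analytic system may live on a compact manifold of any dimension. It need not be invertible or ergodic, and its invariant measure only has to be absolutely continuous. The same holds for all Gevrey classes. As a consequence, no nontrivial factor of such a diffeomorphism has an analytic model (Corollary \ref{nomodel}).

The difficulty in proving that a model does not exist is that the isomorphism is only measurable. To deal with this we use Lusin measurability, as in Garc\'{\i}a-Ramos's work on $\mu$-equicontinuity \cite[Section 2.3]{GR}. There, Lusin measurability is characterized by $\mu$-continuity points: outside a set of small measure, a map is almost constant on each of finitely many small balls. Applied to the change from the metric of the space to the orbit metric, this gives one finite family of sets that works for all times. Lusin's theorem gives a similar reduction for the observables of an analytic system, and we average distances over time. The exceptional set is visited with small frequency, so again one finite family of sets works for all times. After that, only the analytic map remains to be described, and predicting $n$ steps of it takes polynomially many bits. On the other hand, we show that a $C^{r}$-small perturbation of a rotation can display a table of superpolynomial size in $n$ steps.

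Several other ingredients are classical. Counting analytic functions to a given precision is due to Kolmogorov--Tikhomirov \cite{KT}, and we claim no novelty for the general principle of excluding models by counting. The category argument in the Anosov--Katok space follows Fathi--Herman \cite{FH}, and generic disjointness from one given transformation is a theorem of del Junco \cite{dJ}. Magnifying a tiny map by conjugation is the usual source of distortion in diffeomorphism groups (see \cite{CF}). Our smoothed shears are close to the block-slide maps of \cite{BK}, and our tables are chosen by Shannon's random coding argument.

In Section 2 we state the main theorem and prove that the statistics of all Gevrey systems are approximated by one sequence of small finite sets. In Section 3 we construct smooth conjugates of rotations whose statistics are uncorrelated with any such sequence, and we deduce the theorem.

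\section{Models and names}

In this paper $\T=\mathbb{R}/\mathbb{Z}$, $d\geq3$, and $\mu$ is Lebesgue measure on $\T^{d}$. Vectors are measured with the maximum norm, and $\log$ is the natural logarithm. A \textbf{system} $(Z,f,\nu)$ is a continuous map $f$ of a compact metric space $Z$ together with an invariant Borel probability measure $\nu$.

\subsection{Smooth and Gevrey models}

\begin{definition}
A system $(Z,f,\nu)$ is a \textbf{Gevrey system} if $Z$ is a compact smooth manifold of positive dimension (possibly with boundary), $\nu$ is absolutely continuous with respect to volume, and $f$ is a smooth map with the following property. There are $s\geq1$ and an atlas of $Z$ such that every local representative $F$ of $f$ satisfies, on each compact subset of its domain and for some $K$,
\begin{equation}
\left\vert \partial^{\beta}F\right\vert \leq K^{|\beta|+1}(|\beta|!)^{s}\quad\text{for all multi-indices }\beta. \label{gevrey}
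\end{equation}
\end{definition}

By Cauchy's estimates, real-analytic maps satisfy (\ref{gevrey}) with $s=1$.

\begin{definition}[\cite{Fu}]
A \textbf{joining} of $(X,T,\mu')$ and $(Z,f,\nu)$ is a $T\times f$-invariant probability measure on $X\times Z$ with marginals $\mu'$ and $\nu$. The systems are \textbf{disjoint} if $\mu'\times\nu$ is their only joining.
\end{definition}

Let $\mathcal{D}$ be the group of $C^{\infty}$ diffeomorphisms of $\T^{d}$ that preserve $\mu$. With the $C^{\infty}$ topology it is a Polish group. Let $e_{1}$ be the first basis vector and $R_{\alpha}(z)=z+\alpha e_{1}$.

\begin{definition}
The \textbf{Anosov--Katok space} $\mathcal{A}$ is the closure in $\mathcal{D}$ of
\[
\left\{ HR_{\alpha}H^{-1}:H\in\mathcal{D},\ \alpha\in\T\right\} .
\]
\end{definition}

The space $\mathcal{A}$ is Polish and contains the identity. The maps $HR_{\alpha}H^{-1}$ with rational $\alpha$ are dense in it. A homeomorphism is \textbf{strictly ergodic} if it is minimal and uniquely ergodic.

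\begin{theorem}
\label{main}Let $d\geq3$. There is a dense $G_{\delta}$ subset of $\mathcal{A}$ such that every $T$ in it has the following properties.

1) $(\T^{d},T,\mu)$ is disjoint from every Gevrey system.

2) $T$ is strictly ergodic and has zero entropy.
\end{theorem}

The proof is given in Section \ref{last}. Two systems with a common nontrivial factor have a joining other than the product, namely the relatively independent joining over that factor. This gives the following consequence.

\begin{corollary}
\label{nomodel}Arbitrarily $C^{\infty}$-close to the identity there is an ergodic $T\in\mathcal{D}$ such that no nontrivial factor of $T$ is a factor of a Gevrey system. In particular $T$ has no real-analytic model on any compact manifold.
\end{corollary}

\begin{remark}
Absolute continuity cannot be omitted. By Lind--Thouvenot \cite{LT}, every ergodic transformation of finite entropy is isomorphic to a linear automorphism of $\T^{2}$ equipped with a suitable invariant measure.
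\end{remark}

\subsection{Names}

For $b,b'\in I_{n}:=[-1,1]^{n}$ we write
\[
\rho_{n}(b,b'):=\frac{1}{n}\sum_{t=0}^{n-1}|b_{t}-b_{t}'|,\qquad\langle b,b'\rangle:=\frac{1}{n}\sum_{t=0}^{n-1}b_{t}b_{t}'.
\]
A \textbf{law} is a Borel probability measure on $I_{n}$.

\begin{definition}
An \textbf{observable} of a system $(Z,f,\nu)$ is a Borel function $h:Z\rightarrow[-1,1]$. The \textbf{$n$-name} of $z$ is $(h(f^{t}z))_{0\leq t<n}$. Its law under $\nu$ is denoted by $P_{n}(f,h)$.
\end{definition}

Thus $\rho_{n}$ is an averaged, finite-time version of the orbit metric of \cite{GR}, read through $h$.

\begin{definition}
The \textbf{distance} and the \textbf{correlation} of two laws $P,P'$ are
\[
\bar{d}(P,P'):=\inf_{\pi}\int\rho_{n}(b,b')\,d\pi,\qquad\cor(P,P'):=\sup_{\pi}\int\langle b,b'\rangle\,d\pi,
\]
where $\pi$ runs over the couplings of $P$ and $P'$.
\end{definition}

Two couplings with a common marginal can be glued along it, by making them conditionally independent. This shows that $\bar{d}$ satisfies the triangle inequality. Since $|\langle b,b''\rangle-\langle b',b''\rangle|\leq\rho_{n}(b,b')$, it also shows that
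\begin{equation}
\left\vert \cor(P,P'')-\cor(P',P'')\right\vert \leq\bar{d}(P,P'). \label{lip}
\end{equation}

\begin{lemma}
\label{joining}Let $\pi$ be a joining of two systems with maps $T$ and $f$, and let $\varphi$ and $h$ be observables of them. For every $n$,
\[
\int\varphi(x)h(z)\,d\pi(x,z)\leq\cor\left( P_{n}(T,\varphi),P_{n}(f,h)\right) .
\]
\end{lemma}

\begin{proof}
The $n$-names of $x$ and $z$ form a coupling of the two laws. By invariance, each of the $n$ terms in their inner product has the integral on the left.
\end{proof}

\subsection{Lusin measurability and finite descriptions}

Let $Q=[0,1]^{D}$ and let $J,\ell$ be positive integers. A \textbf{cell} is a pair $c=(i,C)$, where $1\leq i\leq J$ and $C$ is one of the $\ell^{D}$ closed cubes of the grid of mesh $1/\ell$ in $Q$. We write $C^{\ast}$ for the box of points of $Q$ within distance $1/\ell$ of $C$, and $m_{C}$ for normalized Lebesgue measure on $C$.

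\begin{definition}
\label{desc}Let $(Z,f,\nu)$ be a Gevrey system of dimension $D$ and let $h$ be an observable. An \textbf{$\varepsilon$-description} consists of positive integers $J,\ell,K,s$, smooth embeddings $\kappa_{1},\dots,\kappa_{J}:Q\rightarrow Z$, a continuous observable $g$, and, for each cell $c=(i,C)$, an index $j(c)\leq J$ and rational numbers $g_{c}$ and $p_{c}\geq0$, with $\sum p_{c}=1$. We require the following.

1) $\nu(\{g\neq h\})\leq\varepsilon$, and $|g\circ\kappa_{i}-g_{c}|\leq\varepsilon$ on $C^{\ast}$.

2) The measure $\nu_{0}:=\sum_{c}p_{c}(\kappa_{i})_{\ast}m_{C}$ satisfies $|\nu_{0}(E)-\nu(E)|\leq\varepsilon$ for all Borel sets $E$.

3) $f\kappa_{i}(C^{\ast})\subset\kappa_{j(c)}(Q)$, and $F_{c}:=\kappa_{j(c)}^{-1}f\kappa_{i}$ satisfies (\ref{gevrey}) on $C^{\ast}$.

The \textbf{type} of the description is the list $\left( D,J,\ell,K,s,(j(c),g_{c},p_{c})_{c}\right)$.
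\end{definition}

There are only countably many types. The next lemma is the counterpart of the finite covers by balls in \cite[Section 2.3]{GR}. It says that all the merely measurable data can be put in the type.

\begin{lemma}
\label{exists}Every Gevrey system with an observable has an $\varepsilon$-description for every $\varepsilon>0$.
\end{lemma}

\begin{proof}
Choose finitely many closed cubes in the charts of the atlas, and rescale them to $Q$. We can do this so that the resulting maps $\kappa_{i}$ have images whose interiors in $Z$ cover $Z$.

By Lusin's theorem $h$ is continuous on a compact set of measure at least $1-\varepsilon$. By Tietze's theorem this restriction extends to a continuous observable $g$. Uniform continuity of the functions $g\circ\kappa_{i}$ gives 1) for all large $\ell$.

By absolute continuity we can write $\nu=\sum_{i}(\kappa_{i})_{\ast}(\eta_{i}\,dx)$ with nonnegative $\eta_{i}\in L^{1}(Q)$. The averages of $\eta_{i}$ over the cubes of the grid converge to $\eta_{i}$ in $L^{1}$ as $\ell\rightarrow\infty$. After a small change of the weights to make them rational, this gives 2) for all large $\ell$.

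For large $\ell$, each set $f\kappa_{i}(C^{\ast})$ has diameter less than a Lebesgue number of the cover, so $j(c)$ exists. There are finitely many cells, so one pair of integers $K,s$ works in 3).
\end{proof}

\begin{lemma}
\label{compare}Suppose $(Z,f,\nu,h)$ and $(Z',f',\nu',h')$ have $\varepsilon$-descriptions of the same type. Let $L=DK^{2}$. If $|F_{c}-F_{c}'|\leq\delta:=\ell^{-1}(2L)^{-n}$ on $C^{\ast}$ for every cell $c$, then
\[
\bar{d}\left( P_{n}(f,h),P_{n}(f',h')\right) \leq10\varepsilon.
\]
\end{lemma}

\begin{proof}
Choose a cell $c_{0}=(i_{0},C_{0})$ with probabilities $(p_{c})$, and then a point $x_{0}=x_{0}'$ with distribution $m_{C_{0}}$. The points $z=\kappa_{i_{0}}(x_{0})$ and $z'=\kappa_{i_{0}}'(x_{0})$ have distributions $\nu_{0}$ and $\nu_{0}'$. Define inductively
\[
x_{t+1}=F_{c_{t}}(x_{t}),\qquad x_{t+1}'=F_{c_{t}}'(x_{t}'),\qquad c_{t+1}=(i_{t+1},C_{t+1}),
\]
where $i_{t+1}=j(c_{t})$ and $C_{t+1}$ is a cube of the grid that contains $x_{t+1}$.

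Each $F_{c}$ is $L$-Lipschitz on the convex set $C^{\ast}$. So, as long as $x_{t}'\in C_{t}^{\ast}$, we have $|x_{t+1}-x_{t+1}'|\leq L|x_{t}-x_{t}'|+\delta$. By induction, $|x_{t}-x_{t}'|\leq\delta(2L)^{t}\leq1/\ell$ for $t\leq n$. Hence $x_{t}'\in C_{t}^{\ast}$ and the sequences are well defined up to time $n$.

We have $f^{t}z=\kappa_{i_{t}}(x_{t})$ and $f'^{t}z'=\kappa_{i_{t}}'(x_{t}')$. Both $g(f^{t}z)$ and $g'(f'^{t}z')$ are within $\varepsilon$ of $g_{c_{t}}$. Thus the laws of the $g$-names under $\nu_{0}$ and of the $g'$-names under $\nu_{0}'$ are at distance at most $2\varepsilon$.

Since $I_{n}$ has diameter $2$, replacing $\nu_{0}$ by $\nu$ moves the first law by at most $2\varepsilon$. Since $\nu$ is invariant, then replacing $g$ by $h$ moves it by at most $\int|g-h|\,d\nu\leq2\varepsilon$, whatever the value of $n$. The same applies to the second law.
\end{proof}

The following estimate is of the kind found in \cite{KT}.

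\begin{lemma}
\label{count}Fix positive integers $D,K,s$ and a box $B\subset Q$. There is $k$ such that, for every $m\geq2$, the real functions on $B$ that satisfy (\ref{gevrey}) can be divided into at most $2^{m^{k}}$ classes, each of uniform diameter at most $(2K+1)2^{-m}$.
\end{lemma}

\begin{proof}
Let $\gamma=(2DKm^{s})^{-1}$ and divide $B$ into at most $\gamma^{-D}$ boxes with sides at most $\gamma$. On each of them, approximate $F$ by its Taylor polynomial of degree $m-1$ at a corner. The error is at most
\[
\frac{(D\gamma)^{m}}{m!}K^{m+1}(m!)^{s}\leq K(DK\gamma m^{s})^{m}=K2^{-m}.
\]
The polynomial has at most $m^{D}$ coefficients, each of modulus at most $K^{m}m^{sm}$. Round them down to multiples of $2^{-m}m^{-D}$. Two functions with the same rounded coefficients on all the boxes differ by at most $(2K+1)2^{-m}$. The number of possible lists of rounded coefficients is at most
\[
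\left( 3K^{m}m^{sm}2^{m}m^{D}\right) ^{m^{D}\gamma^{-D}},
\]
and the logarithm of this number is bounded by a polynomial in $m$.
\end{proof}

\begin{theorem}
\label{nets}There are nonempty finite sets $\mathcal{N}_{n}$ of laws on $I_{n}$, with
\begin{equation}
|\mathcal{N}_{n}|\leq2^{n^{\log n}}, \label{size}
\end{equation}
such that for every Gevrey system $(Z,f,\nu)$ and every observable $h$,
\[
\lim_{n\rightarrow\infty}\ \min_{P\in\mathcal{N}_{n}}\bar{d}\left( P_{n}(f,h),P\right) =0.
\]
\end{theorem}

\begin{proof}
Enumerate the pairs consisting of a rational $\varepsilon>0$ and a type, and consider the $i$th pair. Apply Lemma \ref{count} to every coordinate of every $F_{c}$, taking for $m$ a fixed multiple of $n$ such that $(2K+1)2^{-m}\leq\ell^{-1}(2L)^{-n}$. We obtain $k_{i}\geq1$ such that, for all $n\geq2$, the $\varepsilon$-descriptions of this type fall into at most $2^{n^{k_{i}}}$ classes, and any two members of a class satisfy the hypothesis of Lemma \ref{compare}. Let $\mathcal{N}_{n,i}$ contain one law $P_{n}(f,h)$ from each nonempty class. Every system with an $\varepsilon$-description of this type has its law within $10\varepsilon$ of $\mathcal{N}_{n,i}$.

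Let $\mathcal{N}_{n}$ be the union of the $\mathcal{N}_{n,i}$ with $i\leq n$ and $k_{i}+1\leq\log n$. If this union is empty, let $\mathcal{N}_{n}$ consist of one arbitrary law. Then (\ref{size}) holds. Each $\mathcal{N}_{n,i}$ is contained in $\mathcal{N}_{n}$ for all large $n$, so Lemma \ref{exists} completes the proof.
\end{proof}

\section{Conjugates of rotations}

In this section we construct smooth maps whose names are almost uncorrelated with every law in $\mathcal{N}_{n}$. We write points of $\T^{d}$ as $z=(x,y)$, with $x\in\T^{d-2}$ and $y\in\T^{2}$. The rotation $R_{\alpha}$ moves only the coordinate $x_{1}$.

\subsection{Shears}

Let
\[
A=\begin{pmatrix}1&0\\1&1\end{pmatrix}\begin{pmatrix}1&1\\0&1\end{pmatrix},\qquad v=\left( 1,\tfrac{1+\sqrt{5}}{2}\right) ,\qquad\lambda=\tfrac{3+\sqrt{5}}{2},
\]
so that $Av=\lambda v$ and $\lambda>2$.

\begin{lemma}
\label{equi}Let $\psi$ be a continuous function on $\T^{d}$ with $\int\psi\,d\mu=0$, and let $\varepsilon>0$. There are $\Sigma\in\mathcal{D}$, commuting with every $R_{\alpha}$, and $\Lambda>0$ such that
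\[
\left\vert \frac{1}{\Lambda}\int_{0}^{\Lambda}\psi\circ\Sigma(x,y+tv)\,dt\right\vert \leq\varepsilon\quad\text{for all }(x,y).
\]
\end{lemma}

\begin{proof}
For an integer $M$ let $\Sigma(x,y)=(x+y_{1}(M,M^{2},\dots,M^{d-2}),y)$. If $\psi$ is a nontrivial character, then $\int\psi\circ\Sigma(x,y)\,dy$ vanishes identically for all large $M$, because a nonzero polynomial has finitely many roots. By uniform approximation, for our $\psi$ we can fix $M$ so that this integral has modulus at most $\varepsilon/2$ for all $x$. The slope of $v$ is irrational. Hence, again by checking on characters, the average in the statement converges uniformly to this integral as $\Lambda\rightarrow\infty$.
\end{proof}

The matrix $A$ is not isotopic to the identity on $\T^{2}$, so we replace it by a map that is. For $m\geq2$ choose a smooth $\sigma_{m}:\T\rightarrow[0,1]$ such that
\begin{equation}
\sigma_{m}(t)=t\ \text{ for }m^{-2}\leq t\leq1-m^{-2},\qquad\Vert\sigma_{m}\Vert_{C^{r}}\leq C_{r}m^{2r}\ \text{ for all }r. \label{saw}
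\end{equation}
It is enough to multiply the function $t$ on $[0,1]$ by a rescaled cutoff at each endpoint. Put
\[
U(y)=(y_{1}+\sigma_{m}(y_{2}),y_{2}),\qquad V(y)=(y_{1},y_{2}+\sigma_{m}(y_{1})),\qquad G=VU.
\]
For $u\in\mathbb{R}^{2}$ define the area preserving diffeomorphism
\[
\Gamma_{u}(y):=G^{m}\left( G^{-m}(y)+u\right) .
\]
Note that $\Gamma_{u}^{-1}=\Gamma_{-u}$.

\begin{lemma}
\label{amplify}For every $u$ we have $\Gamma_{u}(y)=y+A^{m}u$ outside a set of $y$ of measure at most $8/m$.
\end{lemma}

\begin{proof}
The maps $G$ and $A$ agree outside a set of measure at most $4m^{-2}$, and both preserve area. So $G^{m}$ and $A^{m}$ agree outside a set $\Omega$ of measure at most $4/m$. Write $y=G^{m}(y')$. If $y'\notin\Omega$ and $y'+u\notin\Omega$, then $\Gamma_{u}(y)=A^{m}y'+A^{m}u=y+A^{m}u$.
\end{proof}

\begin{definition}
An \textbf{elementary field} on $\T^{2}$ is a vector field that is constant or is one of $\pm(\sigma_{m}(y_{2}),0)$ and $\pm(0,\sigma_{m}(y_{1}))$.
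\end{definition}

The flow of an elementary field $X$ is $y\mapsto y+tX(y)$, and it preserves area. The map $\Gamma_{u}$ is a composition of $4m+1$ time-one maps of elementary fields. Only the middle field, which is the constant $u$, depends on $u$. Thus a translation of order one can be produced on most of the torus in $4m+1$ moves, and the only move that knows the translation is exponentially small.

\subsection{Tables}

The aim of this subsection is the following result.

\begin{proposition}
\label{dense}Let $\mathcal{N}_{n}$ be finite sets of laws that satisfy (\ref{size}). Let $T_{0}=H_{0}R_{p/q}H_{0}^{-1}$ with $H_{0}\in\mathcal{D}$, let $\varphi$ be a continuous observable on $\T^{d}$ with $\int\varphi\,d\mu=0$, and let $r\geq1$ and $0<\varepsilon<1/2$. There are $T\in\mathcal{A}$ arbitrarily $C^{r}$-close to $T_{0}$, and arbitrarily large $n$, such that
\[
\cor\left( P_{n}(T,\varphi),P\right) \leq10\varepsilon\quad\text{for every }P\in\mathcal{N}_{n}.
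\]
\end{proposition}

We first set up the construction. Apply Lemma \ref{equi} to $\varphi\circ H_{0}$ and replace $H_{0}$ by $H_{0}\Sigma$, which does not change $T_{0}$. We may then assume that $\psi:=\varphi\circ H_{0}$ satisfies
\begin{equation}
\left\vert \frac{1}{\Lambda}\int_{0}^{\Lambda}\psi(x,y+tv)\,dt\right\vert \leq\varepsilon\quad\text{for all }(x,y). \label{mean}
\end{equation}
Fix a smooth $\zeta:\mathbb{R}\rightarrow[0,1]$, with compact support in $(0,1)$, that equals $1$ on $[\varepsilon,1-\varepsilon]$. Fix also a smooth $\chi:\mathbb{R}\rightarrow[0,1]$ that equals $0$ on $(-\infty,1/3]$ and $1$ on $[2/3,\infty)$. From now on $C$ denotes constants that depend only on the objects fixed so far.

Let $m$ be a large integer and put
\[
N=2^{\lfloor\sqrt{m}\rfloor},\qquad S=m(m^{2}+8m+2),\qquad n=S^{r+1}m^{2r+1},\qquad\alpha=\frac{p}{q}+\frac{1}{qn}.
\]
Observe that $n$ is a multiple of $m$ and is polynomial in $m$, while $N$ is superpolynomial and subexponential in $m$.

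A \textbf{table} is an array $\omega=(\omega_{a,j})$, with $1\leq a\leq N$ and $1\leq j\leq m$, of numbers in $[0,\Lambda]$. The \textbf{address} of $\xi\in\T$ is the index $a$ with $\xi\in[(a-1)/N,a/N)$. For $\xi$ with address $a$ let
\[
u_{j}(\xi):=\lambda^{-m}\,\zeta(N\xi-a+1)\,\omega_{a,j}\,v.
\]
This defines smooth maps $u_{j}:\T\rightarrow\mathbb{R}^{2}$ with
\begin{equation}
\Vert u_{j}\Vert_{C^{r}}\leq C\lambda^{-m}N^{r}. \label{tiny}
\end{equation}

Divide $[0,1)$ into $m$ equal intervals, called \textbf{rounds}. Divide each round into $m^{2}+8m+2$ equal intervals, called \textbf{slots}. The slots are the intervals $[(i-1)/S,i/S)$ with $1\leq i\leq S$. We assign an elementary field $X_{i,\xi}$ to slot $i$ as follows. In round $j$,

1) the first $4m+1$ slots carry the fields that make up $\Gamma_{u_{j}(\xi)}$, in the order in which they are applied;

2) the next $m^{2}$ slots, which we call \textbf{idle}, carry the zero field;

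3) the last $4m+1$ slots carry the fields that make up $\Gamma_{-u_{j}(\xi)}$.

Let $E_{i,\xi}^{t}$ be the flow of $X_{i,\xi}$. For $\tau$ in slot $i$ define
\[
B(\tau,\xi):=E_{i,\xi}^{\chi(S\tau-i+1)}\circ E_{i-1,\xi}^{1}\circ\cdots\circ E_{1,\xi}^{1}.
\]
This map is locally constant in $\tau$ near the endpoints of the slots, and it is the identity near the endpoints of the rounds. So $B$ is a smooth family of area preserving diffeomorphisms of $\T^{2}$, parametrized by $(\tau,\xi)\in\T^{2}$. In the idle slots of round $j$ it equals $\Gamma_{u_{j}(\xi)}$.

For a point $(x,y)$ we write $\tau=qx_{1}$ and $\xi=nqx_{1}$, both in $\T$. Define
\[
H(x,y):=(x,B(\tau,\xi)y),\qquad T_{\omega}:=H_{0}HR_{\alpha}H^{-1}H_{0}^{-1}.
\]
Then $H\in\mathcal{D}$ and $T_{\omega}\in\mathcal{A}$. The rotation $R_{\alpha}$ adds $1/n$ to $\tau$ and leaves $\xi$ unchanged. Hence in $n$ steps an orbit goes through all the rounds while keeping its address.

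\begin{lemma}
\label{close}As $m\rightarrow\infty$, $T_{\omega}\rightarrow T_{0}$ in the $C^{r}$ topology, uniformly in $\omega$.
\end{lemma}

\begin{proof}
We have
\[
HR_{\alpha}H^{-1}(x,y)=\left( x+\alpha e_{1},\ B(\tau+1/n,\xi)B(\tau,\xi)^{-1}y\right) .
\]
For $\tau$ in slot $i$ put
\[
\Delta_{i}(\tau):=\chi(S\tau-i+1+S/n)-\chi(S\tau-i+1).
\]
We claim that
\[
B(\tau+1/n,\xi)B(\tau,\xi)^{-1}y=y+\Delta_{i}(\tau)X_{i,\xi}(y).
\]
If $\tau+1/n$ is also in slot $i$, this is the flow property of $E_{i,\xi}^{t}$. Otherwise, since $S/n<1/3$, the point $\tau$ is in the last third of slot $i$ and $\tau+1/n$ is in the first third of the next slot. In that case both sides equal $y$.

By the mean value theorem, $\Vert\Delta_{i}\Vert_{C^{r}}\leq CS^{r+1}/n$. Now regard $X_{i,\xi}(y)$ as a function of $(x,y)$. If it is one of the shear fields, its $C^{r}$ norm is at most $Cm^{2r}$ by (\ref{saw}). If it is $\pm u_{j}(nqx_{1})$, its $C^{r}$ norm is at most $C\lambda^{-m}(Nn)^{r}$ by (\ref{tiny}), and this tends to zero. By Leibniz's rule, the $C^{r}$ distance from $HR_{\alpha}H^{-1}$ to $R_{p/q}$ is at most
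\[
\frac{CS^{r+1}m^{2r}}{n}+\frac{1}{n}\leq\frac{C}{m}.
\]
Conjugation by the fixed map $H_{0}$ is continuous in the $C^{r}$ topology.
\end{proof}

Next we describe the names of $T_{\omega}$. By uniform continuity there is a finite set $\mathcal{Z}\subset\T^{d}$, independent of $m$, and a Borel map $z\mapsto\hat{z}\in\mathcal{Z}$ such that
\begin{equation}
|\psi(z+z')-\psi(\hat{z}+z')|\leq\varepsilon\quad\text{for all }z,z'\in\T^{d}. \label{round}
\end{equation}
For $0\leq k,t<n$ let $j(k,t)$ be the round that contains $(k+t)/n$ modulo $1$. For fixed $k$, each round occurs for exactly $n/m$ values of $t$. Let $\Theta=\mathcal{Z}\times\{0,\dots,n-1\}$. For an address $a$ and $\theta=((\hat{x},\hat{y}),k)\in\Theta$ define $w_{a,\theta}\in I_{n}$ by
\[
w_{a,\theta}(t):=\psi\left( \hat{x}+t\alpha e_{1},\ \hat{y}+\omega_{a,j(k,t)}v\right) .
\]
For $z\in\T^{d}$ let $a(z)$ be the address of $\xi$, and let $\theta(z)=(\hat{z},\lfloor n\tau\rfloor)$, with $\tau$ taken in $[0,1)$. Each address has $\mu$-measure $1/N$. Let $W_{\omega}$ be the law of $w_{a(z),\theta(z)}$ under $\mu$.

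\begin{lemma}
\label{names}For all large $m$ and every table, $\bar{d}\left( P_{n}(T_{\omega},\varphi),W_{\omega}\right) \leq6\varepsilon$.
\end{lemma}

\begin{proof}
The map $H_{0}H$ preserves $\mu$. So $P_{n}(T_{\omega},\varphi)$ is the law of the name of $H_{0}H(z)$, where $z=(x,y)$ has distribution $\mu$. The $t$th entry of this name is
\[
b_{t}(z)=\psi\left( x+t\alpha e_{1},\ B(\tau+t/n,\xi)y\right) .
\]
Fix $t$ and write $a=a(z)$. Since $m$ divides $n$, the point $\tau+t/n$ lies in round $j=j(\lfloor n\tau\rfloor,t)$. We have
\[
B(\tau+t/n,\xi)y=y+\omega_{a,j}v
\]
unless one of the following happens.

1) The point $\tau+t/n$ is not in an idle slot. This has measure at most $(8m+2)/m^{2}$.

2) $\zeta(N\xi-a+1)\neq1$. This has measure at most $2\varepsilon$.

3) The point $y$ is in the exceptional set of Lemma \ref{amplify} for $u_{j}(\xi)$. By Fubini's theorem this has measure at most $8/m$.

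For large $m$ these sets have total measure at most $5\varepsilon/2$. Outside them, (\ref{round}) gives $|b_{t}(z)-w_{a(z),\theta(z)}(t)|\leq\varepsilon$. The integral of this difference is therefore at most $6\varepsilon$. Average over $t$.
\end{proof}

We will use Hoeffding's inequality \cite{Ho}: if $Y_{1},\dots,Y_{m}$ are independent random variables with values in $[-1,1]$, the probability that their average exceeds its expectation by more than $\varepsilon$ is at most $e^{-m\varepsilon^{2}/2}$.

\begin{lemma}
\label{random}For all large $m$ there is a table $\omega$ such that $\cor(W_{\omega},P)\leq4\varepsilon$ for every $P\in\mathcal{N}_{n}$.
\end{lemma}

\begin{proof}
Choose the entries $\omega_{a,j}$ independently and uniformly in $[0,\Lambda]$. Fix $b\in I_{n}$, an address $a$, and $\theta=(\hat{z},k)$. Then
\[
\langle w_{a,\theta},b\rangle=\frac{1}{m}\sum_{j=1}^{m}Y_{j},\qquad Y_{j}:=\frac{m}{n}\sum_{t:\,j(k,t)=j}w_{a,\theta}(t)\,b_{t}.
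\]
The variable $Y_{j}$ depends only on $\omega_{a,j}$ and takes values in $[-1,1]$. By (\ref{mean}) its expectation is at most $\varepsilon$. Define
\[
\mathcal{B}_{a}:=\left\{ b\in I_{n}:\max_{\theta\in\Theta}\langle w_{a,\theta},b\rangle>2\varepsilon\right\} .
\]
This set depends only on row $a$ of the table. By Hoeffding's inequality, each fixed $b$ belongs to $\mathcal{B}_{a}$ with probability at most $|\mathcal{Z}|ne^{-m\varepsilon^{2}/2}$.

Fix a law $P$, and call $a$ \textbf{heavy} for $P$ if $P(\mathcal{B}_{a})>\varepsilon/N$. By Fubini's theorem and Markov's inequality, $a$ is heavy with probability at most
\[
\gamma_{m}:=\varepsilon^{-1}N|\mathcal{Z}|ne^{-m\varepsilon^{2}/2},
\]
and $\gamma_{m}\rightarrow0$. These events are independent for different addresses. So, once $\gamma_{m}^{\varepsilon}\leq1/4$, the probability that more than $\varepsilon N$ addresses are heavy is at most $2^{N}\gamma_{m}^{\varepsilon N}\leq2^{-N}$.

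We have $(\log n)^{2}\leq C(\log m)^{2}$, and hence $n^{\log n}<N$ for large $m$. By (\ref{size}), $|\mathcal{N}_{n}|2^{-N}<1$. Thus there is a table for which every $P\in\mathcal{N}_{n}$ has at most $\varepsilon N$ heavy addresses. Fix this table and $P\in\mathcal{N}_{n}$.

Any coupling of $W_{\omega}$ and $P$ lifts to a random triple $(a,\theta,b)$ in which $(a,\theta)$ is distributed as $(a(z),\theta(z))$ and $b$ has law $P$. Since $a$ is uniformly distributed,
\[
\Pr(b\in\mathcal{B}_{a})\leq\Pr(a\text{ is heavy})+\sum_{a'\text{ not heavy}}P(\mathcal{B}_{a'})\leq2\varepsilon.
\]
Outside this event $\langle w_{a,\theta},b\rangle\leq2\varepsilon$, and on it the inner product is at most $1$. Its expectation is therefore at most $4\varepsilon$.
\end{proof}

\begin{proof}[Proof of Proposition \ref{dense}]
Take $m$ large and let $T=T_{\omega}$, with the table of Lemma \ref{random}. Lemma \ref{close} makes $T$ as close to $T_{0}$ as we wish. Lemma \ref{names} and (\ref{lip}) bound each correlation by $6\varepsilon+4\varepsilon$.
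\end{proof}

\subsection{Disjointness}\label{last}

Let $\Phi$ be the countable set of functions $\cos(2\pi k\cdot z)$ and $\sin(2\pi k\cdot z)$, with $k\in\mathbb{Z}^{d}\setminus\{0\}$.

\medskip

\begin{proof}[Proof of Theorem \ref{main}]
By Baire's theorem we can treat the two properties separately.

1) Take the sets $\mathcal{N}_{n}$ of Theorem \ref{nets}. For $\varphi\in\Phi$ and $i\geq1$ let
\[
\mathcal{U}(\varphi,i):=\left\{ T\in\mathcal{A}:\max_{P\in\mathcal{N}_{n}}\cor\left( P_{n}(T,\varphi),P\right) <1/i\text{ for some }n\geq i\right\} .
\]
For fixed $n$, the law $P_{n}(T,\varphi)$ depends $\bar{d}$-continuously on $T$. So $\mathcal{U}(\varphi,i)$ is open by (\ref{lip}). Every nonempty open subset of $\mathcal{A}$ contains, for some $r$, a $C^{r}$ neighborhood in $\mathcal{A}$ of a map $H_{0}R_{p/q}H_{0}^{-1}$. So $\mathcal{U}(\varphi,i)$ is dense by Proposition \ref{dense}.

Suppose $T$ belongs to all these sets. Let $\pi$ be a joining of $(\T^{d},T,\mu)$ with a Gevrey system $(Z,f,\nu)$, let $h$ be an observable of that system, and let $\varphi\in\Phi$. By Lemma \ref{joining} and (\ref{lip}), for every $n$,
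\[
\int\varphi\otimes h\,d\pi\leq\max_{P\in\mathcal{N}_{n}}\cor\left( P_{n}(T,\varphi),P\right) +\min_{P\in\mathcal{N}_{n}}\bar{d}\left( P_{n}(f,h),P\right) .
\]
The second term tends to zero by Theorem \ref{nets}. The first term has lower limit at most zero by the choice of $T$. Hence $\int\varphi\otimes h\,d\pi\leq0$, and replacing $h$ by $-h$ shows that the integral vanishes. The constants and $\Phi$ span a dense subspace of $C(\T^{d})$, so $\pi=\mu\times\nu$.

2) This part is the argument of \cite{FH}. For $\varphi\in\Phi$ and $i\geq1$ consider the open set of $T\in\mathcal{A}$ such that
\[
\left\Vert \frac{1}{n}\sum_{t=0}^{n-1}\varphi\circ T^{t}\right\Vert _{\infty}<1/i\quad\text{for some }n.
\]
To see that it is dense, start from $H_{0}R_{p/q}H_{0}^{-1}$. For an integer $M$ let
\[
\Sigma(z)=z+qx_{1}(0,M,M^{2},\dots,M^{d-1}).
\]
This map belongs to $\mathcal{D}$ and commutes with $R_{p/q}$. For irrational $\alpha$, the Birkhoff averages of $\varphi$ under $T=H_{0}\Sigma R_{\alpha}\Sigma^{-1}H_{0}^{-1}$, at the point $H_{0}(z)$, converge uniformly in $z$ to
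\[
\int_{0}^{1}\varphi\circ H_{0}\left( z+t(1,qM,\dots,qM^{d-1})\right) dt.
\]
As in Lemma \ref{equi}, this integral tends to zero uniformly in $z$ as $M\rightarrow\infty$. Fix a large $M$ and let $\alpha$ tend to $p/q$. Then $T$ stays in the open set and tends to $H_{0}R_{p/q}H_{0}^{-1}$.

If $T$ belongs to all these sets, every invariant probability measure gives integral zero to every $\varphi\in\Phi$, and so it equals $\mu$. Since $\mu$ has full support, $T$ is also minimal.

Finally, the set of $T\in\mathcal{A}$ such that $T^{n}$ is at uniform distance less than $1/i$ from the identity for some $n\geq i$ is open. It is dense because it contains the periodic maps. A map in all these sets is rigid, and hence has zero entropy with respect to $\mu$. By unique ergodicity its topological entropy is zero as well.
\end{proof}

\begin{remark}
The diffeomorphisms of Theorem \ref{main} are weakly mixing, since they are disjoint from all rotations of the circle.
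\end{remark}

\begin{remark}
There is no such example on the circle, where a diffeomorphism that preserves a smooth volume is conjugate to an isometry. Our construction needs one coordinate to keep time and two more for the map $G$. We do not know whether every ergodic area preserving $C^{\infty}$ diffeomorphism of a compact surface has a real-analytic model.
\end{remark}

\end{document}
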